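\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\ATF}{ATF}
\newcommand{\pf}{\noindent\textbf{Proof: }}
\renewcommand{\qed}{\hfill{$\square$}\medskip}

\begin{document}

\title{Rips' Theorem for affine and topological actions on $\R$-trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the finitely generated groups that act freely on an $\R$-tree by
dilations, and those that do so by homeomorphisms. The former are built from
free abelian groups and surface groups by taking free products and adding
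handles, and we determine exactly which dilation factors occur. The latter are
built from free abelian groups by taking free products and attaching one-holed
tori and four-holed spheres. All of these groups are finitely presented and act
freely by isometries on $\Z^n$-trees.
\end{abstract}

\section*{Introduction}

By Rips' Theorem (see \cite{GLP,BF}, and \cite{MS} for the surface groups), a
finitely generated group acts freely by isometries on an $\R$-tree precisely
when it is a free product of free abelian groups and fundamental groups of
closed surfaces with $\chi\leq-2$. The purpose of this paper is to prove the
corresponding theorems for dilations and for homeomorphisms.

Let $\alpha:G\to\R_{>0}$, $g\mapsto\alpha_g$, be a homomorphism. An action of
$G$ on an $\R$-tree is \emph{$\alpha$-affine} if $d(gx,gy)=\alpha_gd(x,y)$ for
all $g$, $x$ and $y$. Such actions were studied by I. Liousse \cite{Liousse},
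who found groups that have a free affine action but no free isometric one.
S. O Rourke \cite{OR} extended the theory to $\Lambda$-trees and introduced the
class $\ATF(\Lambda)$ of groups with a free affine action on a $\Lambda$-tree.
For $\Lambda=\Z^n$ he went on to give a structure theory \cite{OR-comb}.

Much less has been known in the original case $\Lambda=\R$. A. Martino and
O Rourke \cite{MOR} showed that Liousse's particular groups act freely by
isometries on $\Z^n$-trees. The strongest general result that we know of is due
to G. Levitt \cite{Levitt}: a finitely \emph{presented} group that acts freely
by homeomorphisms on an $\R$-tree is free abelian or splits over a (possibly
trivial) cyclic group. This leaves open which groups have such actions, and
whether the finitely generated ones are finitely presented.

Let $\Sigma$ be a compact connected surface with non-empty boundary. We say that
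$G$ is obtained by \emph{attaching} $\Sigma$ to $H_1,\ldots,H_k$ if it is the
fundamental group of a connected graph of groups of the following form. The
vertex groups are $\pi_1\Sigma$ and the $H_i$. There is one edge for each
boundary component of $\Sigma$, and it identifies the corresponding boundary
subgroup with an infinite cyclic subgroup of some $H_i$. If $\Sigma$ is a
one-holed torus then
$$G=\langle H,a,b\ |\ [a,b]=u\rangle$$
with $u\in H$ of infinite order, and we speak of \emph{adding a handle}.

\begin{theorem}\label{main-affine}
Let $\mathcal{A}$ be the smallest class of pairs $(G,\alpha)$ such that
\begin{enumerate}
\item $(\Z^n,\alpha)\in\mathcal{A}$ if $\alpha$ is trivial or injective;
\item $(\pi_1S,1)\in\mathcal{A}$ if $S$ is a closed surface with
$\chi(S)\leq-2$;
\item $(A*B,\alpha)\in\mathcal{A}$ if $(A,\alpha|_A)$ and $(B,\alpha|_B)$ belong
to $\mathcal{A}$;
\item $(G,\alpha)\in\mathcal{A}$ if $G=\langle H,a,b\ |\ [a,b]=u\rangle$ with
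$u\neq1$, $(H,\alpha|_H)\in\mathcal{A}$, and $\alpha_a\neq1$ or $\alpha_b\neq1$.
\end{enumerate}
A finitely generated group $G$ has a free $\alpha$-affine action on an $\R$-tree
if and only if $(G,\alpha)\in\mathcal{A}$.
\end{theorem}

When $\alpha$ is trivial this is Rips' Theorem. In general it says that adding
handles accounts for the whole difference between the affine and isometric
theories. For homeomorphisms one more operation is needed.

\begin{theorem}\label{main-top}
Let $\mathcal{T}$ be the smallest class of groups that contains every $\Z^n$ and
is closed under taking the free product of two groups, adding a handle, and
attaching a four-holed sphere. The following are equivalent for a finitely
generated group $G$.
\begin{enumerate}
\item $G$ acts freely by homeomorphisms on an $\R$-tree.
\item $G$ acts freely by bi-Lipschitz homeomorphisms on an $\R$-tree.
\item $G\in\mathcal{T}$.
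\end{enumerate}
\end{theorem}

We deduce that the result of Martino and O Rourke holds in complete generality.

\begin{corollary}\label{main-cor}
A finitely generated group that acts freely by homeomorphisms on an $\R$-tree is
finitely presented, and acts freely by isometries on a $\Z^n$-tree for some $n$.
In particular this is true of every finitely generated $\ATF(\R)$ group.
\end{corollary}

Following Levitt's strategy, we pass to an isometric action by finding an
invariant measure. Ours comes from a packing argument like the one used to
construct Haar measure, and this needs no finite presentation. We then apply the
structure theorem for isometric actions due to Z. Sela \cite{Sela} and
V. Guirardel \cite{Gui08}, which itself rests on Rips' work. In the other
direction we blow up leaves of foliations in the manner of Denjoy; for handles
this is modelled on Liousse's examples.

The most delicate point is to show that only surfaces with a handle can occur in
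an affine action (Theorem~\ref{denjoy}). For planar surfaces this is a version
of Denjoy's closest return argument (compare \cite{LR}). That argument fails for
Klein bottles with holes, and a different one is needed. It uses the stable
marriage algorithm of D. Gale and L. Shapley \cite{GS}.

\section{Fundamentals}

\subsection{Free actions by automorphisms}\label{s-free}

We refer to \cite{Chiswell} for the basic theory of trees. A \emph{direction} at
a point $x$ of an $\R$-tree $X$ is a component of $X\setminus\{x\}$. An
\emph{automorphism} of $X$ is a bijection $g$ with $g[x,y]=[gx,gy]$ for all $x$
and $y$. Every homeomorphism is an automorphism. An automorphism is continuous
on each segment, so if it maps a segment into itself then it has a fixed point.

In this subsection and the next, $G$ is a non-trivial finitely generated group
acting freely on $X$ by automorphisms. Each $g\neq1$ is then hyperbolic in the
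sense of \cite[\S1.3]{OR}. Thus it has an \emph{axis} $A_g$, which is a closed
linear $g$-invariant subtree, and if $p$ is the projection of $x$ to $A_g$ then
$[x,g^nx]$ is the concatenation of $[x,p]$, $[p,g^np]$ and $[g^np,g^nx]$ for
$n\geq1$. The segments $g^n[p,gp]$ ($n\in\Z$) cover $A_g$, since otherwise the
orbit of $p$ would accumulate at a fixed point.

It follows that $G$ is torsion-free and that every $G$-invariant subtree
contains $A_g$. So there is a minimal invariant subtree, and we replace $X$ by
it. Let $K$ be the finite subtree spanned by a point and its images under the
generators and their inverses. Then $X=GK$, and every segment is covered by
finitely many translates of $K$.

\begin{lemma}\label{lipschitz}
There is a bounded $\R$-tree metric on $X$, with the same segments, for which
$G$ acts by bi-Lipschitz homeomorphisms.
\end{lemma}

\pf Let $|g|$ denote word length, choose $0<c<1$ with $\sum_gc^{|g|}<\infty$,
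and put
$$d'(x,y)=\sum_{g\in G}c^{|g|}\,\mathrm{length}(K\cap g[x,y]).$$
This function is bounded, is positive for $x\neq y$, and is additive and
continuous along segments. It is therefore an $\R$-tree metric with the same
segments. Clearly $d'(hx,hy)\leq c^{-|h|}d'(x,y)$. \qed

\subsection{An invariant measure}

\begin{proposition}\label{measure}
There is a non-zero $G$-invariant function $\mu$ from the segments of $X$ to
$[0,\infty)$ such that $\mu[x,z]=\mu[x,y]+\mu[y,z]$ whenever $y\in[x,z]$.
\end{proposition}

\pf A \emph{germ} is a class of non-degenerate segments $[x,y]$ with a given
initial point $x$, two such segments being equivalent if their intersection is
non-degenerate. For a segment $I$, let $\hat I$ be the set of germs represented
by subsegments of $I$. The sets $\hat I$ form a basis for a Hausdorff topology
on the set of germs. Each $\hat I$ is compact, by the usual least upper bound
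argument.

Write $K$ as a union of segments $I_1,\ldots,I_r$. The compact open set
$\hat K=\bigcup\hat I_i$ meets every orbit of germs. By Zorn's Lemma there is
therefore a minimal non-empty closed invariant set $M$ of germs. Choose
$\xi\in M$. If $G\xi\cap\hat K$ is finite then $\mu(I)=|G\xi\cap\hat I|$ has the
required properties, so assume that it is infinite.

For a segment $J$ with $\xi\in\hat J$, let $N_J(I)$ be the supremum of the sizes
of families of translates of $J$ that lie in $I$ and have disjoint interiors. We
claim that $N_J(I)$ is finite. The translates of $\hat J$ cover $M$ by
minimality, so finitely many of them, say $g_1\hat J,\ldots,g_n\hat J$, cover
$M\cap\hat I$. Let $E$ be the set of endpoints of the segments $g_iJ\cap I$. If
$hJ\subseteq I$, then $h\xi\in M\cap\hat I$, so $hJ$ overlaps some $g_iJ$. If
$hJ$ missed $E$, it would be properly contained in $g_iJ$, and
$g_i^{-1}h\neq1$ would have a fixed point. So $hJ$ meets $E$. It follows that
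$N_J(I)\leq2|E|$.

Since $G\xi\cap\hat K$ is infinite, we can choose short representatives $J_n$ of
$\xi$ with $N_n=\sum_iN_{J_n}(I_i)\geq n$. Fix a non-principal ultrafilter and
put $\mu(I)=\lim N_{J_n}(I)/N_n$. If $I$ is subdivided into $I'$ and $I''$, then
$$N_J(I')+N_J(I'')\leq N_J(I)\leq N_J(I')+N_J(I'')+1.$$
Thus $\mu$ is additive. It is invariant and $\sum_i\mu(I_i)=1$. It is finite
because every segment is covered by finitely many translates of the $I_i$. \qed

\begin{proposition}\label{collapse}
There is an isometric action of $G$ on an $\R$-tree $Y$, and an equivariant map
$f:X\to Y$, with the following properties.
\begin{enumerate}
\item $Y$ is spanned by $f(X)$, and $f[x,x']\subseteq[fx,fx']$ for all
$x,x'\in X$.
\item If $g\neq1$ fixes $y\in Y$ then $f(A_g)=\{y\}$. In particular arc
stabilisers in $Y$ are trivial.
\item $G$ fixes no point of $Y$.
\end{enumerate}
\end{proposition}

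\pf The pseudometric $\mu[x,x']$ is $0$-hyperbolic. The associated metric space
therefore embeds equivariantly in an $\R$-tree $Y$ which it spans
\cite[\S2.4]{Chiswell}, and (1) holds.

Suppose that $g\neq1$ has a fixed point in $Y$. With $x$ and $p$ as in
\S\ref{s-free}, we have $d_Y(fx,g^nfx)=2\mu[x,p]+n\mu[p,gp]$. This is bounded,
so $\mu[p,gp]=0$ and $f(A_g)$ is a single point $y$. The same formula shows that
$[y,fx]\cap[y,gfx]=\{y\}$ for all $x$. Every point of $Y$ lies on some $[y,fx]$,
so $y$ is the only fixed point of $g$. This proves (2).

If $G$ fixed $y$, then $f^{-1}(y)$ would be a non-empty invariant subtree. It
would then equal $X$, forcing $\mu=0$. \qed

\subsection{Surfaces and their dual trees}\label{s-surf}

We recall some standard facts about measured foliations; see
\cite{FLP,Levitt83}, and \cite{Sch,DN} for the non-orientable case. A measured
foliation $\F$ of a compact surface $\Sigma$, tangent to the boundary, is
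\emph{arational} if $i(c,\F)>0$ for every essential non-peripheral simple closed
curve $c$. A surface with non-abelian fundamental group carries such a foliation
only if it is a one-holed torus or has $\chi\leq-2$. On the one-holed torus and
the four-holed sphere, examples come from linear foliations of $\R^2/\Z^2$ with
irrational slope.

It is convenient to collapse each boundary circle to a \emph{marked point}. We
then regard $\Sigma$ as the complement of the marked points in a closed surface
$S$. After collapsing saddle connections, we may assume that no leaf joins two
singular or marked points. Every infinite half-leaf is then dense. By a
\emph{separatrix} we mean a half-leaf issuing from a marked point. A
\emph{transversal} is a compact arc transverse to $\F$ whose interior avoids the
singular and marked points.

Add the lifts of the marked points, which we call \emph{cusps}, to the universal
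cover $\tilde\Sigma$. The leaf space is an $\R$-tree $Y_\Sigma$, on which
$\pi_1\Sigma$ acts by isometries with trivial arc stabilisers. Transversals in
$\tilde\Sigma$ embed in $Y_\Sigma$, and every segment is a finite union of their
images. The points with non-trivial stabiliser correspond bijectively to the
cusps, and their stabilisers are the boundary subgroups.

Let $y$ be such a point, with stabiliser $\langle w\rangle$. The separatrices at
the cusp can be listed in order as $\sigma_i$ ($i\in\Z$), with
$w\sigma_i=\sigma_{i+k}$ for some $k\geq1$. The directions at $y$ are given by
the sectors $\delta_i$ between $\sigma_i$ and $\sigma_{i+1}$. The image of a
transversal that crosses $\sigma_i$ passes through $y$, from $\delta_{i-1}$ to
$\delta_i$ or vice versa.

\section{Examples}

These examples illustrate the theorems of the Introduction, and are not used in
their proofs.

\begin{example}[One-relator groups]
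Let $u$ be any non-trivial element of a finitely generated free group $F$. Then
$\langle F,a,b\ |\ [a,b]=u\rangle$ is $\ATF(\R)$: take $\alpha_a=2$, and let
$\alpha$ be trivial on $F$ and on $b$. The fundamental group
$\langle a,b,c\ |\ [a,b]=c^2\rangle$ of the closed surface with $\chi=-1$ has a
free $\alpha$-affine action exactly when $\alpha$ is non-trivial. Liousse's
groups with relations $[x_1,y_1]=\cdots=[x_n,y_n]$ arise by adding $n-1$ handles
to the free group on $x_1$ and $y_1$.
\end{example}

\begin{example}[A group in $\mathcal{T}$ that is not $\ATF(\R)$]
The group
$$G=\langle x,a,b,c,d,e,f\ |\ [a,b]=x^3,\ [c,d]=a,\ [e,f]=b\rangle$$
is obtained from $\Z$ by adding three handles, so it acts freely by
homeomorphisms on an $\R$-tree. Any $\alpha:G\to\R_{>0}$ is trivial on the
subgroup $H=\langle x,a,b\ |\ [a,b]=x^3\rangle$. A free affine action of $G$
would therefore restrict to a free isometric action of $H$. This contradicts
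Rips' Theorem, since the abelianisation of $H$ has an element of order $3$.
\end{example}

\section{Constructions}

\subsection{Blowing up points}

Let $Y$ be an $\R$-tree and $V$ a countable subset. Suppose given an $\R$-tree
$(X_v,d_v)$ for each $v\in V$, and a point $a(\delta)\in X_v$ for each direction
$\delta$ at $v$. For $y\notin V$ let $X_y$ be a single point. Put
$X=\coprod_{y\in Y}X_y$, and let $f:X\to Y$ be the projection.

For $p\in X$ and $y\in Y$ we define $p_y\in X_y$. If $f(p)=y$ then $p_y=p$. If
$y\in V$ and $f(p)$ lies in the direction $\delta$ at $y$, then
$p_y=a(\delta)$. Otherwise there is no choice. Fix $\epsilon\in\{0,1\}$ and put
$$d(p,q)=\epsilon\, d_Y(fp,fq)+\sum_{v\in V}d_v(p_v,q_v).$$
Only those $v$ in $[fp,fq]$ contribute to the sum.

\begin{lemma}\label{blowup}
If $0<d(p,q)<\infty$ whenever $p\neq q$, then $(X,d)$ is an $\R$-tree, in which
$[p,q]=\bigcup_{y\in[fp,fq]}[p_y,q_y]$.
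\end{lemma}

\pf As a sum of pseudometrics, $d$ is a metric. Write $I(p,q)$ for the given
union, ordered lexicographically. This order is dense and complete, and $d$ is
additive along it. The function $r\mapsto d(p,r)$ is continuous on $I(p,q)$,
since the tails of the series for $d(p,q)$ tend to $0$. So $I(p,q)$ is isometric
to $[0,d(p,q)]$.

Given $p$, $q$ and $r$, let $y$ be the median of their images in $Y$, and let
$m$ be the median of $p_y$, $q_y$ and $r_y$. Then $I(p,q)=I(p,m)\cup I(m,q)$,
and similarly for the other two pairs. So these geodesics form a tripod. Hence
$X$ is $0$-hyperbolic as well as geodesic. \qed

\subsection{Attaching surfaces}\label{s-attach}

\begin{proposition}\label{top-constr}
Every group in $\mathcal{T}$ acts freely by automorphisms on an $\R$-tree.
\end{proposition}

\pf The group $\Z^n$ acts freely on $\R$. Suppose that $G$ is obtained by one of
the three operations from finitely generated groups $H_i$ that have such
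actions.

For a free product let $Y$ be the Bass--Serre tree and $V$ its vertex set. If a
surface $\Sigma$ is attached, choose an arational foliation of $\Sigma$. Form
$Y$ by taking a copy of $Y_\Sigma$ for each surface vertex of the Bass--Serre
tree and a point for each other vertex. For each edge, glue the point concerned
to the fixed point of the edge group in the adjacent copy of $Y_\Sigma$. Let $V$
be the set of gluing points.

In either case $G$ acts on $Y$ by isometries with trivial arc stabilisers, and
it acts freely on $Y\setminus V$. The stabiliser of $v\in V$ is a conjugate of
some $H_i$, and it permutes the directions at $v$ freely. We can therefore
choose, equivariantly, trees $X_v$ on which these stabilisers act freely, and
points $a(\delta)$.

By Lemma~\ref{lipschitz} we can metrise the $X_v$, not equivariantly, so that
their diameters have a finite sum. Lemma~\ref{blowup} now applies with
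$\epsilon=1$. The description of the segments there does not involve the metrics
$d_v$, so $G$ acts on $X$ by automorphisms. The action is clearly free. \qed

\begin{proposition}\label{aff-constr}
If $(G,\alpha)\in\mathcal{A}$ then $G$ has a free $\alpha$-affine action on an
$\R$-tree.
\end{proposition}

\pf In case (1) of the definition, use translations of $\R$ or dilations of
$(0,\infty)$. Case (2) is proved in \cite{MS}. Case (3) is the free product
theorem of \cite[\S3.1]{OR}.

Consider case (4), and let $H$ have a free $\alpha$-affine action on $X_H$.
Regard $\Sigma$ as $\R^2/\Z^2$ with marked point $0$, and write $\bar g$ for the
image in $\Z^2$ of $g\in\pi_1\Sigma=\langle a,b\rangle$. There is a non-zero
linear form $\lambda$ on $\R^2$ with $\alpha_g=e^{\lambda(\bar g)}$ for
$g\in\pi_1\Sigma$. Choose a vector $e$ of irrational slope with $\lambda(e)>0$,
and foliate $\Sigma$ by lines parallel to $e$. Construct $Y$ and $V$ as in the
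previous proof.

Let $y\in V$ be the point fixed by $H$. Number the separatrices at the
corresponding cusp so that $u\sigma_i=\sigma_{i+2}$, and so that $g\sigma_0$
projects to the ray $\bar g+\R_{>0}e$ in $\R^2$ for each $g\in\pi_1\Sigma$. The
directions of $Y$ at $y$ form two free $H$-orbits, represented by $\delta_0$ and
$\delta_1$. Put $X_y=X_H$, and $a(\delta_0)=a(\delta_1)=x$ for some $x\in X_H$.
Extend these choices equivariantly, with $d_{gy}(gp,gq)=\alpha_gd_y(p,q)$. This
is consistent because the action of $H$ is $\alpha$-affine. Take $\epsilon=0$.

Suppose that $[fp,fq]$ contains the image of a transversal $\tau$ in
$\tilde\Sigma$. A crossing of $\tau$ with $g\sigma_1$ contributes nothing to
$d(p,q)$. A crossing with $g\sigma_0$ contributes $\alpha_gc$, where
$c=d_y(u^{-1}x,x)>0$. Since separatrices are dense, it follows that $d(p,q)>0$
whenever $fp\neq fq$.

We may take $\tau$ to project to a straight segment $\bar\tau$ orthogonal to
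$e$. Distinct translates $g\sigma_0$ that cross $\tau$ then give distinct
lattice points $\bar g$ in the half-strip $\bar\tau-\R_{>0}e$. The sum of
$e^{\lambda(\bar g)}$ over these points converges because $\lambda(e)>0$. Every
segment of $Y$ is a finite union of translates of images of such $\tau$, so $d$
is finite.

Thus $X$ is an $\R$-tree by Lemma~\ref{blowup}. The action of $G$ is free and
$\alpha$-affine by construction. \qed

\subsection{Isometric actions on $\Z^n$-trees}

Call a group \emph{$\Lambda$-free} if it acts freely, by isometries and without
inversions, on a $\Lambda$-tree. Write $\ell$ for translation length. Like
\cite{MOR}, we use H. Bass's combination theorem \cite[3.8]{Bass}, in the
following special case. \emph{Let $B$ have such an action on a $\Lambda$-tree,
and let $p,q\in B$ generate maximal abelian subgroups. Suppose that $p$ is not
conjugate to $q^{-1}$, that $\ell(p)=\ell(q)$, and that this length lies in no
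proper convex subgroup of $\Lambda$. Then $\langle B,s\ |\ sqs^{-1}=p\rangle$ is
$(\Z\times\Lambda)$-free.} (The ends to be joined are the attracting end of $p$
and the repelling end of $q$.)

\begin{proposition}\label{zn}
Every group in $\mathcal{T}$ is $\Z^n$-free for some $n$.
\end{proposition}

\pf This property holds for $\Z^n$, and it passes to free products and to
subgroups. Let $H$ be $\Lambda$-free, where $\Lambda\cong\Z^n$, with tree $X_H$
and basepoint $x$. Replacing $\Lambda$ by $\frac12\Lambda$, we may assume that
$d(x,hx)\in2\Lambda$ for all $h\in H$. We build $(\Z\times\Lambda)$-trees for
free products by joining copies of $X_H$ with segments.

To add a handle, put $B=H*\langle b\rangle$, $p=ub$ and $q=b$. Let $y$ be the
midpoint of $[x,ux]$, and join $x$ to $by$ equivariantly by a segment of length
$(1,0)$. Then $\ell(p)=(1,d(y,ux))=(1,d(y,x))=\ell(q)$.

A group obtained by attaching a four-holed sphere to $H_1,\ldots,H_k$ is a free
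factor of one obtained by attaching it to $H=H_1*\cdots*H_k$. The latter has the
form $\langle B,s\ |\ sqs^{-1}=p\rangle$, where
$$B=H*\langle r\rangle*\langle t\rangle,\qquad p=u_0ru_1r^{-1},\qquad
q^{-1}=u_2tu_3t^{-1},$$
and the $u_i$ are non-trivial elements of $H$. Write
$d(x,u_0x)+d(x,u_1x)=2\lambda$ and $d(x,u_2x)+d(x,u_3x)=2\lambda'$. Join $x$ to
$rx$ by a segment of length $(1,\lambda')$, and to $tx$ by one of length
$(1,\lambda)$. Then $\ell(p)=\ell(q)=(2,2\lambda+2\lambda')$.

In both cases the other hypotheses of Bass's theorem follow from normal forms in
the free product $B$. \qed

\section{Decompositions}

\subsection{Actions by homeomorphisms}

We need the following case of the Main Theorem of \cite{Gui08}, which goes back
to \cite{Sela}. \emph{Let a finitely generated group $G$ have a non-trivial
minimal isometric action on an $\R$-tree with trivial arc stabilisers. Then
either $G$ splits over the trivial group, or the tree is a graph of actions in
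which each vertex tree is simplicial, is a line, or is dual to an arational
foliation of a compact $2$-orbifold.}

\begin{proposition}\label{surface}
Let $G$ be finitely generated, non-abelian and freely indecomposable, and let it
act freely by automorphisms on an $\R$-tree. Let $Y$ be as in
Proposition~\ref{collapse}. Then there is a surface $\Sigma$ with an arational
foliation, an embedding $\pi_1\Sigma\leq G$ and an equivariant embedding
$Y_\Sigma\subseteq Y$, such that the following hold.
\begin{enumerate}
\item $\Sigma$ is a one-holed torus or $\chi(\Sigma)\leq-2$. If $\Sigma$ is
closed then $G=\pi_1\Sigma$.
\item If $\Sigma_0\subseteq\Sigma$ is a one-holed torus or a four-holed sphere,
none of whose boundary curves is null-homotopic in $\Sigma$, then $G$ is
obtained by attaching $\Sigma_0$ to finitely generated subgroups.
\end{enumerate}
\end{proposition}

\pf Apply the theorem just quoted to the minimal subtree of $Y$, and cut the
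simplicial vertex trees into their edges. Consider the bipartite tree whose
vertices are the non-degenerate vertex trees and the points where two of them
meet, with edges given by incidence. The action of $G$ on this tree is minimal
\cite[Lemma 4.9]{Gui04}. Since $G$ is freely indecomposable and not cyclic, no
edge stabiliser is trivial.

As $G$ is torsion-free and arc stabilisers are trivial, no element reflects a
segment. So the stabiliser of a vertex tree that is a segment or a line is
abelian and acts freely on it. Such a vertex tree could meet no other, and $G$
would be abelian. Hence there is a vertex tree dual to an orbifold $\Sigma$,
which is a surface because $G$ is torsion-free.

The incident edge groups are stabilisers of points of $Y_\Sigma$, so they are
boundary subgroups. If $\Sigma$ is closed there are none, and $G=\pi_1\Sigma$.
Part (1) now follows from \S\ref{s-surf}. In general $G$ is the fundamental
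group of a graph of spaces in which $\Sigma$ is glued in along some of its
boundary circles. Cutting this space along $\partial\Sigma_0$ gives (2). The
vertex groups are finitely generated because $G$ and the edge groups are. \qed

To see that repeated decomposition terminates, we use the first $\ell^2$-Betti
number $\beta$. It is finite and non-negative for finitely generated groups, and
equals $n-1$ for a free group of rank $n\geq1$. Consider a finite graph of
groups whose vertex groups are infinite and whose edge groups are trivial or
infinite cyclic. Then $\beta$ of its fundamental group is the sum of $\beta$
over the vertex groups, plus the number of trivial edge groups \cite{FV}.

Consequently, suppose that a finitely generated torsion-free group $G$ is the
free product of two non-trivial groups $H_i$, or is obtained by attaching
$\Sigma_0$ as above to groups $H_i$. Then
\begin{equation}\label{betti}
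\beta(H_i)\leq\beta(G)-1\quad\mbox{for all }i.
\end{equation}

\noindent\textbf{Proof of Theorem~\ref{main-top} and Corollary~\ref{main-cor}: }
Proposition~\ref{top-constr} and Lemma~\ref{lipschitz} show that (3) implies
(2), and (2) obviously implies (1).

Assume (1), and use induction on the integer part of $\beta(G)$. If $G$ is
abelian then $G\cong\Z^n$. If $G$ is a non-trivial free product, its factors are
finitely generated and act freely, so they belong to $\mathcal{T}$ by
(\ref{betti}). Otherwise Proposition~\ref{surface} applies. A surface with
$\chi\leq-2$ contains a suitable four-holed sphere, namely the union of two
adjacent pairs of pants in a pants decomposition. So in all cases $G$ is
obtained by attaching a one-holed torus or a four-holed sphere to finitely
generated subgroups. These belong to $\mathcal{T}$ by (\ref{betti}), and hence
so does $G$.

Groups in $\mathcal{T}$ are visibly finitely presented, so the corollary follows
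from Proposition~\ref{zn}. \qed

\subsection{Summable separatrices}

Let $\Sigma$ carry an arational foliation $\F$, and let
$\alpha:\pi_1\Sigma\to\R_{>0}$ be a homomorphism. Call a separatrix
\emph{summable} if, for a lift $\sigma$ of it and every transversal $\tau$ in
$\tilde\Sigma$,
$$\sum\{\alpha_g:g\in\pi_1\Sigma,\ g\sigma\mbox{ crosses }\tau\}<\infty.$$

\begin{lemma}\label{summable}
In Proposition~\ref{surface}, suppose that the given action on $X$ is
$\alpha$-affine. Then each marked point of $\Sigma$ has a summable separatrix.
\end{lemma}

\pf Let $y$, $w$, $\sigma_i$ and $\delta_i$ be as in \S\ref{s-surf}, and regard
the $\delta_i$ as directions in $Y$. By Proposition~\ref{collapse} we have
$f(A_w)=\{y\}$, and $f^{-1}(\delta_i)$ is a non-empty subtree of $X$ disjoint
from $A_w$. This subtree therefore projects to a single point $a_i$ of $A_w$.
Since $a_{i+k}=wa_i\neq a_i$, there is an $i$ for which $B=[a_{i-1},a_i]$ is
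non-degenerate.

Given $\tau$, choose $x,x'\in X$ so that $[fx,fx']$ contains its image. If
$g\sigma_i$ crosses the interior of $\tau$, then one of $fx$ and $fx'$ lies in
$g\delta_{i-1}$ and the other in $g\delta_i$. Hence $gB\subseteq[x,x']$. For
different $g$ these segments lie in different fibres $f^{-1}(gy)$, so they are
disjoint. Thus $\sum\alpha_g\,d(a_{i-1},a_i)\leq d(x,x')$. \qed

\begin{theorem}\label{denjoy}
Suppose that $\Sigma$ has marked points $p_1,\ldots,p_b$, where $b\geq1$, and
that each $p_j$ has a summable separatrix $\rho_j$. Then $\alpha$ is
non-trivial, and $\Sigma$ contains a one-holed torus.
\end{theorem}

\pf A separatrix crosses each transversal infinitely often, so $\alpha$ is
non-trivial. Suppose that $\Sigma$ contains no one-holed torus. Then the closed
surface $S$ is a sphere, a projective plane or a Klein bottle.

Choose a closed $1$-form $\omega$ on $\Sigma$ with periods $\log\alpha_g$. Near
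each $p_j$ we take it to be a constant multiple of the angular form, in polar
coordinates for which the separatrices are radial. Choose a short radial
transversal $\kappa_j$ at $p_j$, so that $\omega$ vanishes along $\kappa_j$.

We write $O(1)$ for a quantity bounded in terms of $\Sigma$ and $\alpha$ alone.
We allow paths of integration to pass through marked points; pushing a path off
a marked point changes its integral by $O(1)$.

Let $c$ be a simple closed curve in $\Sigma$ that is zero in $H_1(S;\R)$. Either
$c$ bounds a disc in $S$, or cutting $S$ along $c$ gives a disc or an annulus.
In each case $c$ or $2c$ is homologous in $\Sigma$ to a sum of at most $b$
peripheral curves. Therefore
\begin{equation}\label{bounded}
\int_c\omega=O(1).
\end{equation}

If $\sigma$ is a lift of $\rho_j$, the integral of $\omega$ along $g\sigma$, up
to its crossing with a fixed lift of $\kappa_i$, is a constant minus
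$\log\alpha_g$. Fix a number $D$ that is large compared with all the $O(1)$
terms below. By summability, only finitely many of these integrals are less than
$D$. After shortening the $\kappa_i$ we may therefore assume that
\begin{equation}\label{deep}
\int\omega\geq D\quad\mbox{along $\rho_j$, from $p_j$ to any later point of any
$\kappa_i$.}
\end{equation}

\begin{claim}
There are initial segments $k_j\subseteq\kappa_j$ and $r_j\subset\rho_j$ such
that each $r_j$ ends at the far end of some $k_i$, and
$\Gamma=\bigcup_j(k_j\cup r_j)$ is a disjoint union of simple closed curves.
\end{claim}

We run the Gale--Shapley algorithm. Initially $k_j=\kappa_j$ and $r_j=\{p_j\}$,
and every $r_j$ is \emph{free}. At each step, extend a free $r_j$ until it next
meets some $k_i$. Cut $k_i$ back to the point of contact, and declare $r_j$ to
be \emph{held} by $k_i$. If $k_i$ already held a segment, that segment becomes
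free. The separatrices are simple and disjoint, so at each stage the interiors
of the $r_j$ miss all the $k_i$.

While some $r_j$ is free, some $k_i$ has never held a segment and so is still
equal to $\kappa_i$. No $r_j$ can pass through that $\kappa_i$. Since every
$\rho_j$ meets every $\kappa_i$, the lengths of the $r_j$ are bounded, and the
process stops. Each $k_i$ then holds exactly one $r_j$, which proves the claim.
\medskip

Orient $\Gamma$ so that it runs inwards along $k_j$ and outwards along $r_j$.
Add to $\omega$ the differential of a function that vanishes on the $k_j$ and
near the marked points, so as to make $\omega\geq0$ along $\Gamma$. This
preserves (\ref{bounded}), and it preserves (\ref{deep}) for points of the
$k_i$.

Each component of $\Gamma$ has integral at least $D$. By (\ref{bounded}) it is
non-zero in $H_1(S;\R)$. So $S$ is a Klein bottle, and each component is either
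one-sided or separates $S$ into two M\"obius bands. Cutting $S$ along $\Gamma$
gives a chain of at most $b+1$ \emph{pieces}, each an annulus or a M\"obius
band.

\begin{claim}
There is a fibration $\Phi:S\to\R/\Z$ with circle fibres, which increases along
$\Gamma$, such that the intervals $\Phi(k_j)$ are pairwise disjoint. The fibres
meet the pieces in arcs, called \emph{level arcs}, each of which has integral
$O(1)$.
\end{claim}

For a component $\gamma$ of $\Gamma$, put $h=1$ if $\gamma$ is one-sided and
$h=2$ otherwise. Put $a_\gamma=h^{-1}\int_\gamma\omega$. Since $\omega\geq0$ on
$\gamma$, we can parametrise $\gamma$ by $\R/h\Z$ so that a subarc of parameter
length $\theta$ has integral within $1$ of $a_\gamma\theta$. Each boundary
circle of a piece is then parametrised by $\R/2\Z$, and has integral
$2a_\gamma+O(1)$.

Fibre a M\"obius piece by arcs joining the boundary points $\theta$ and
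$\theta+1$. Such an arc, together with the half of the boundary between its
ends, is homotopic to the core. The core and the half-boundary both have
integral $a_\gamma+O(1)$, so the arc has integral $O(1)$.

Now consider an annular piece between $\gamma$ and $\gamma'$. Its two boundary
circles are homotopic up to orientation, and both have large positive integral.
So they are coherently oriented, and $a_\gamma=a_{\gamma'}+O(1)$. Take an arc
across the annulus, and slide its end along $\gamma'$ until its integral is
$O(1)$. Rotate the parametrisation of $\gamma'$ so that the two ends of this arc
have the same parameter. Extend the arc to a fibration of the annulus by arcs
joining points with equal parameters. All of these have integral $O(1)$, since
$a_\gamma=a_{\gamma'}+O(1)$. The pieces form a chain, so these rotations can be
made one after another.

Let $\Phi$ be the parameter modulo $1$, extended to be constant on the arcs. It
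has degree one on a one-sided curve, so its fibres are connected. As $\omega$
vanishes on $k_j$, we may give $k_j$ arbitrarily small parameter length. A small
perturbation of the parameters then makes the $\Phi(k_j)$ disjoint. This proves
the claim.
\medskip

Choose $b$ fibres, one between each pair of consecutive intervals $\Phi(k_j)$.
They are zero in $H_1(S;\R)$, and each consists of at most $2b+2$ level arcs.
They cut $\Sigma$ into $b$ pairs of pants. Let $P$ be the one containing $k_j$.
It has a puncture at $p_j$, a lower boundary $m^-$ and an upper boundary $m^+$.

\begin{claim}
$i(m^-,\F)\leq i(m^+,\F)$.
\end{claim}

Let $\Sigma_P$ be the cover of $\Sigma$ corresponding to $\pi_1P$. It consists
of a copy of $P$, with a lower and an upper funnel attached along $m^-$ and
$m^+$. The map $\Phi$ lifts to a real function on $\Sigma_P$. Every simple
closed curve in $\Sigma_P$ is null-homotopic, peripheral or homotopic to
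$m^\pm$, so it has integral $O(1)$ by (\ref{bounded}). Let $\rho$ be the lift of
$\rho_j$ that starts at the puncture of $P$.

Suppose that the claim is false. Give $\Sigma$ a complete hyperbolic metric of
finite area, and straighten $\F$ to a geodesic lamination and $P$ to a geodesic
pair of pants. Some leaf of the lamination then contains an arc in $P$ with both
ends on $m^-$. This arc separates the puncture from $m^+$. The geodesic ray
corresponding to $\rho_j$ cannot cross it, and so leaves $P$ through $m^-$.
Hence $\rho$ eventually stays in the lower funnel. We now return to the original
curves, and stop $\rho$ at a point of the lower funnel that lies on a lift of
some $k_i$.

Cut $\rho$ at its crossings with lifts of the $k_i$. The first subarc is a lift
of $r_j$. Each of the others has interior disjoint from the preimage of
$\Gamma$, and so lies in a component of the preimage of a piece. Such a
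component is an infinite strip, because the cores of the pieces are non-zero in
$H_1(S;\R)$.

Identify each strip with a strictly convex plane region in which the level arcs
are the vertical chords, and replace each subarc by the chord with the same
ends. Disjoint arcs give disjoint chords, so $\rho$ remains simple. Its
integrals up to the crossings are unchanged, and now $\Phi$ is monotone on each
subarc.

Let $\eta$ be the arc of $\Gamma$ in $P$ that runs down from $p_j$ to $m^-$. Let
$x$ be the first point of $\rho$, after its start, on $\eta\cup m^-$. It does
not lie on the lift of $r_j$, where $\Phi$ is too large. If $x\in\eta$ then
$x\in k_j$, and joining $x$ to $p_j$ along $k_j$ gives a simple closed curve.
The integral along $\rho$ up to $x$ is then $O(1)$, contradicting (\ref{deep}).

So $x$ lies on $m^-$, in the interior of a chord along which $\Phi$ decreases.
Let $z$ be the terminal point of this chord. Let $x'$ be the end of the level
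arc through $x$ on the same side of the strip as $z$. The part of $\rho$ up to
$x$ forms a simple closed curve with $\eta$ and an arc of $m^-$. The rest of the
chord is homotopic to the path that follows the level arc from $x$ to $x'$ and
then runs down $\Gamma$ to $z$.

Therefore, up to $O(1)$, the integral along $\rho$ from $p_j$ to $z$ is the sum
of three terms:
\begin{itemize}
\item the integral down $\eta$, which is at most $0$;
\item the integral along $m^-$ from the foot of $\eta$ to $x'$, which is $O(1)$
because this path consists of boundedly many level arcs;
\item the integral down $\Gamma$ from $x'$ to $z$. This is at most $O(1)$, since
each marked point passed contributes $O(1)$ while each complete $r_i$
contributes at most $-D$.
\end{itemize}
The total is at most $O(1)$. As $z$ lies on a lift of some $k_i$, this again
contradicts (\ref{deep}), and the claim is proved.
\medskip

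The pairs of pants are arranged in a cycle, so equality holds in the last claim
for each of them. An arc of the geodesic lamination from $m^-$ to itself would
then force an arc from $m^+$ to itself, and conversely. Two such arcs would
cross, so neither occurs.

It follows that every leaf crosses the annulus $S\setminus m^-$ from one side to
the other. The first return map of the lamination to $m^-$ preserves the
transverse measure. It reverses the cyclic order, because $S$ is a Klein bottle.
After collapsing the gaps of the lamination it is therefore a reflection of a
circle, and its square is the identity. So the lamination has a closed leaf,
which contradicts arationality. \qed

\subsection{Affine actions}

\begin{lemma}\label{handle}
If a surface $\Sigma$ contains a one-holed torus and
$\alpha:\pi_1\Sigma\to\R_{>0}$ is non-trivial, then $\Sigma$ contains a
one-holed torus on which $\alpha$ is non-trivial.
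\end{lemma}

\pf Let the given torus be a neighbourhood of two curves $a$ and $b$ that cross
once, and suppose that $\alpha$ is trivial on it. The fundamental group of the
complement is generated by simple loops, so the complement contains a simple
closed curve $c$ with $\alpha_c\neq1$. If $c$ is one-sided, replace it by the
boundary of its neighbourhood. Let $a'$ be a band sum of $a$ and $c$ along an
arc that avoids $b$. Then $a'$ is two-sided, it crosses $b$ once, and
$\alpha_{a'}=\alpha_c^{\pm1}$. A neighbourhood of $a'\cup b$ is the required
torus. \qed

\noindent\textbf{Proof of Theorem~\ref{main-affine}: }
One implication is Proposition~\ref{aff-constr}. For the other, let $G$ have a
free $\alpha$-affine action, and use induction on the integer part of
$\beta(G)$.

If $G$ is abelian and non-trivial, then $G\cong\Z^n$ preserves an axis. It thus
acts freely by affine maps on an interval of $\R$, and these maps extend to
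$\R$. If some $\alpha_g\neq1$, then the fixed point of $g$ in $\R$ is fixed by
all of $G$, and so $\alpha$ is injective. Hence $(G,\alpha)\in\mathcal{A}$. If
$G$ is a non-trivial free product, apply (\ref{betti}) and the inductive
hypothesis to the factors.

Otherwise let $\Sigma$ be as in Proposition~\ref{surface}. If $\Sigma$ is closed
then $G=\pi_1\Sigma$ and $\chi(\Sigma)\leq-2$. So either $\alpha$ is trivial and
$(G,\alpha)\in\mathcal{A}$, or $\alpha$ is non-trivial on $\pi_1\Sigma$ and
$\Sigma$ contains a one-holed torus. If $\Sigma$ has boundary, the latter
alternative holds by Lemma~\ref{summable} and Theorem~\ref{denjoy}.

By Lemma~\ref{handle} and Proposition~\ref{surface}(2), we now have
$G=\langle H,a,b\ |\ [a,b]=u\rangle$, where $H$ is finitely generated,
$u\neq1$, and $\alpha$ is non-trivial on $\langle a,b\rangle$. The action of $H$
is free and affine, so $(H,\alpha|_H)\in\mathcal{A}$ by (\ref{betti}). Therefore
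$(G,\alpha)\in\mathcal{A}$. \qed

\end{document}
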